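\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\renewcommand{\labelenumi}{(\alph{enumi})}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\D}{\mathcal D}
\newcommand{\B}{\mathcal B}
\newcommand{\G}{\mathcal G}
\newcommand{\T}{\mathcal T}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbN}{\mathbb N}
\newcommand{\bbR}{\mathbb R}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SP}{\mathrm{Sp}}
\newcommand{\VN}{\mathrm{VN}}
\newcommand{\tr}{{\mathsf t}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\pair}[1]{\left\langle #1\right\rangle}

\begin{document}

\title{Failure of Spectral Synthesis for Cartan Pairs and Cartan Triples}
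\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The spectral theorem of Donsig, Fuller and Pitts classifies the Bures-closed bimodules of a full Cartan triple. We settle the question of whether it extends to weak-$*$ closed bimodules. It does not: the extension fails for every free probability measure preserving action of $\SL_3(\bbZ)$ or $\SP_4(\bbZ)$. In particular, the spectral theorem for bimodules stated by Muhly, Saito and Solel is false. For a lattice in a connected semisimple Lie group with finite center, the extension holds for all free actions exactly when every simple factor has real rank at most one. Our construction also gives groups whose Fourier algebras fail Ditkin's condition at infinity.
\end{abstract}

\maketitle

\section{Introduction}

By the theorem of Feldman and Moore~\cite{FM}, the elements of a separably acting von Neumann algebra with a Cartan MASA can be viewed as matrices indexed by a measured equivalence relation. In 1988, Muhly, Saito and Solel~\cite{MSS} asserted that each weak-$*$ closed bimodule over the MASA consists of all the matrices supported on some subset of the relation. Their proof was later found to be incomplete, and the assertion has remained open; see~\cite{CPZ,CS2}.

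The assertion is correct if the weak-$*$ topology is replaced by the Bures topology. This was proved for Cartan pairs by Cameron, Pitts and Zarikian~\cite{CPZ}, and for full Cartan triples $(\M,\N,\D)$ by Donsig, Fuller and Pitts~\cite{DFP}. The question left open in~\cite{DFP} is whether every weak-$*$ closed $\N$-bimodule is Bures closed. When this is so, the triple is said to satisfy \emph{spectral synthesis}. Fulman~\cite{Ful} proved synthesis for hyperfinite equivalence relations. Cameron and Smith~\cite{CS2} proved it for crossed products by groups with the approximation property (AP) of Haagerup and Kraus~\cite{HK}.

In this paper we show that spectral synthesis can fail, even for a Cartan MASA in a II$_1$ factor. Our main result, Theorem~\ref{main}, applies to \emph{every} free probability measure preserving action of $\SL_n(\bbZ)$, $n\ge3$, and of $\SP_{2n}(\bbZ)$, $n\geq2$. It produces distinct weak-$*$ closed bimodules, one for each projection in $\D$, which all have the same support. It also produces a weak-$*$ closed triangular algebra which is not Bures closed. Thus self-adjointness cannot be dropped from the theorem that intermediate von Neumann algebras are Bures closed~\cite[Theorem~5.12]{DFP}. In Theorem~\ref{lattices} we obtain the converse of the Cameron--Smith theorem for lattices in connected semisimple Lie groups with finite center. We do not know whether this converse holds for all countable groups.

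The examples come from harmonic analysis. A locally compact group $G$ satisfies \emph{Ditkin's condition at infinity} if every $y$ in the Fourier algebra $A(G)$ lies in the closure of $yA(G)$. The condition goes back to Eymard~\cite{Ey}, and it has been an open question whether any group fails it; see~\cite{AEK,KL}. In Theorem~\ref{exists} we find, for $\Gamma=\SL_3(\bbZ)$ and $\Gamma=\SP_4(\bbZ)$, elements $x\in C_r^*(\Gamma)$ and $y\in A(\Gamma)$ with disjoint supports and $\pair{x,y}=1$. Both groups therefore fail Ditkin's condition at infinity.

These groups lack the AP, by results of Lafforgue and de la Salle~\cite{LaS} and of Haagerup and de Laat~\cite{HL}. Crann and Neufang~\cite{CN} showed that the AP is equivalent to a Fej\'er theorem for crossed products, and the recent preprint~\cite{BAP} shows that $C_r^*(\SL_3(\bbZ))$ lacks even the Banach space approximation property. The failure of an approximation property excludes a summation method which works for all Fourier series at once. To disprove synthesis, we need a single operator which is not a limit of any finite sums supported in its support.

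We now describe the construction. It uses a sequence of probability measures $w_k$ on $\Gamma$, each a convolution of averages over root subgroups, in which consecutive terms differ only inside a nilpotent subgroup. Such sequences were introduced by Oppenheim~\cite{Op} for $\SL_3(\bbZ)$ and extended to $\SP_4(\bbR)$ by de Laat and de la Salle~\cite{LS}. Moves of this kind are also used in~\cite{BAP}. We prove the estimates we need in Section~\ref{S:est}.

In Section~\ref{S:pair} we arrange that the $w_k$ have disjoint supports, and attach to each step a sign function $s_k$ and an amplitude $\beta$. The step contributes $\beta^{-1}s_k(w_k-w_{k-1})$ to $x$. To $y$ it contributes a function equal to $\beta s_k$ on the supports of $w_{k-1}$ and $w_k$. Where two steps meet, the pointwise product of $x$ and $y$ vanishes because $(s_k-s_{k+1})(s_k+s_{k+1})=0$. Telescoping sums with random signs are familiar from the work of Enflo~\cite{En} and Davie~\cite{Da}. The additional difficulty here is that $\beta$ must tend to zero while the cancellation stays exact. This is handled by Lemma~\ref{gadget}. Section~\ref{S:bim} contains the results on bimodules, and Section~\ref{S:ex} gives examples and the consequences for Fourier algebras.

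\section{Bimodules and singular pairs}

In this section we recall the spectral theorem for Cartan triples and define the object which will obstruct its extension.

A \emph{Cartan triple} $(\M,\N,\D)$ consists of a von Neumann algebra $\M$, a regular abelian von Neumann subalgebra $\D$, and the relative commutant $\N=\D'\cap\M$, which is required to be the range of a faithful normal conditional expectation $E$. The triple is \emph{full} if $\D$ is the center of $\N$. Cartan pairs are the case $\N=\D$. The \emph{Bures topology} is given by the seminorms $b\mapsto\varphi(E(b^*b))^{1/2}$, where $\varphi\in\N_*^+$. Bures-closed convex sets are weak-$*$ closed~\cite[Lemma~3.1]{CS1}.

Let $\G$ be the inverse semigroup of partial isometries normalizing $\D$, and let $q\colon\G\to\mathcal S$ be the quotient map which identifies elements acting in the same way on $\D$. A \emph{spectral set} is a subset of $\mathcal S$ closed under passing to smaller elements and under orthogonal joins.

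\begin{theorem}[{\cite[Proposition~5.8 and Theorem~5.10]{DFP}}]\label{dfp}
For a full Cartan triple, $\B\mapsto q(\B\cap\G)$ is a lattice isomorphism from the Bures-closed $\N$-bimodules onto the spectral sets. A weak-$*$ closed $\N$-bimodule contains the same elements of $\G$ as its Bures closure.
\end{theorem}

Thus spectral sets classify the weak-$*$ closed bimodules if and only if spectral synthesis holds.

Now let $\Gamma$ be a countable group with left regular representation $\lambda$. The Fourier algebra $A(\Gamma)$ consists of the functions $g\mapsto(\lambda_g\xi\mid\eta)$ with $\xi,\eta\in\ell^2(\Gamma)$. It is the predual of $\VN(\Gamma)$, and the finitely supported functions are dense in it. We write $x(g)$ for the Fourier coefficients of $x\in\VN(\Gamma)$. The pairing is $\pair{x,y}=\sum_gx(g)y(g)$ whenever $x$ or $y$ is finitely supported.

A finitely supported function $f$ has two norms, $\norm f=\|\sum_g f(g)\lambda_g\|$ and $\norm f_A$. Both may be computed in any subgroup containing the support of $f$. Both are preserved by automorphisms, by anti-automorphisms, and by multiplication by characters of the group. Also,
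\begin{equation}\label{holder}
\norm{f*h*f'}_A\le\norm f\norm h_A\norm{f'}.
\end{equation}
See~\cite{Ey,KL} for these facts.

\begin{definition}
A \emph{singular pair} for $\Gamma$ consists of $x\in C_r^*(\Gamma)$ and $y\in A(\Gamma)$ such that $x(g)y(g)=0$ for every $g\in\Gamma$, and $\pair{x,y}=1$.
\end{definition}

\begin{lemma}\label{perm}
If $\Gamma$ has a singular pair, then so does every countable group containing $\Gamma$, every finite index subgroup of $\Gamma$, and every group which maps onto $\Gamma$ with finite kernel.
\end{lemma}

\begin{proof}
In the first case, extend $x$ and $y$ by zero. In the second, restrict $x$ and $y$ to each of the finitely many cosets. The resulting pairings add up to $1$, so one is non-zero, and we translate and rescale that pair. In the third case, if $\pi$ is the surjection, use $|\ker\pi|^{-1}x\circ\pi$ and $y\circ\pi$.
\end{proof}

\section{Averages over root subgroups}\label{S:est}

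Our goal in this section is to establish the norm estimates used in the construction. Here and in Section~\ref{S:pair}, either $\Gamma=\SL_3(\bbZ)$ and $m=3$, or $\Gamma=\SP_4(\bbZ)$ and $m=4$. The symplectic form is $\left(\begin{smallmatrix}0&I\\-I&0\end{smallmatrix}\right)$. We write $\lesssim$ for an inequality up to a constant factor.

In terms of matrix units, put
\[
(\mathbf n_1,\dots,\mathbf n_m)=
\begin{cases}
(E_{12},\ E_{13},\ E_{23}),&m=3,\\
(E_{12}-E_{43},\ E_{13},\ E_{14}+E_{23},\ E_{24}),&m=4.
\end{cases}
\]
Let $\mathbf n_{i+m}=\mathbf n_i^\tr$ be the transpose, and let $e_i(t)=I+t\mathbf n_i$. Then $e_1,\dots,e_{2m}$ parametrize the root subgroups of $\Gamma$, with the roots listed in cyclic order. Define
\[
\Phi\colon\bbZ^{2m}\to\Gamma,\qquad \Phi(z)=e_1(z_1)\cdots e_{2m}(z_{2m}).
\]
For $1\le j\le m+1$, call $W_j=\{j,\dots,j+m-1\}$ a \emph{window}, and let $W_j^\circ$ be $W_j$ without its two endpoints. We need three facts.

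\smallskip\noindent\textbf{(R1)} Each window is a system of positive roots whose endpoints are the simple roots. Hence the products $e_j(z_j)\cdots e_{j+m-1}(z_{j+m-1})$ form a nilpotent group $H_j$, the coordinates of an element are unique, and the first and last coordinates are homomorphisms $H_j\to\bbZ$; see~\cite[\S3]{St}. The groups $H_1$ and $H_{m+1}$ are upper and lower unitriangular (order the basis as $1,2,4,3$ when $m=4$). So $\Phi$ is one-to-one.

\smallskip\noindent\textbf{(R2)} Let $1<i<2m$, with $i$ even if $m=4$. Then $e_i(1)$ commutes with $e_{i-1}(1)$ and $e_{i+1}(1)$, and the commutator of these two elements is $e_i(\pm(m-2))$. If $m=4$, the groups generated by $e_2,e_3,e_4$ and by $e_4,e_5,e_6$ are abelian and are normalized by $e_5$ and $e_3$ respectively. Moreover,
\[
e_5(u)e_2(1)e_5(-u)=e_2(1)e_3(u)e_4(u^2),\qquad
e_3(u)e_6(1)e_3(-u)=e_6(1)e_5(u)e_4(-u^2).
\]

\smallskip\noindent\textbf{(R3)} We have $e_1(z_1)\cdots e_m(z_m)=e_m(t_m)\cdots e_1(t_1)$, where $t=p(z)$ and
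\[
p(z)=\begin{cases}
(z_1,\ z_2+z_1z_3,\ z_3),&m=3,\\
(z_1,\ z_2+2z_1z_3+z_1^2z_4,\ z_3+z_1z_4,\ z_4),&m=4.
\end{cases}
\]
The inverse of $p$ is obtained by changing the sign of $z_1$ in the nonlinear terms. For $z^\pm\in\bbZ^m$ put $\tau(z^+,z^-)=(p^{-1}(z^-),p(z^+))$. Then $\tau$ is an involution, and the identity above and its transpose give $\Phi(z)=\Phi(\tau z)^\tr$.

\smallskip
The formulas in (R2) and (R3) are checked by matrix multiplication. We use $\Phi$ to regard functions on $\bbZ^{2m}$ as functions on $\Gamma$. A product $\prod_i f_i(z_i)$ then becomes a convolution of functions on the root subgroups.

Fix a smooth $\psi\ge0$ with compact support in $(1,3)$ such that $\sum_{k\in\bbZ}\psi(t+k)=1$ for all $t$. For a positive integer $N$, the formula $\mu_N(t)=\psi(t/N)/N$ defines a probability measure on $\bbZ\cap[N,3N]$ with $\mu_N\le1/N$. For $0<|\theta|\le1/2$,
\begin{equation}\label{muhat}
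|\widehat\mu_N(\theta)-1|\lesssim N|\theta|,\qquad |\widehat\mu_N(\theta)|\lesssim (N|\theta|)^{-1},
\end{equation}
the second by summation by parts. For $X\in\Gamma$, write $X[N]=\sum_t\mu_N(t)\lambda_{X^t}$.

The first lemma is a Hilbert space estimate of the kind found in~\cite{Op,LS}.

\begin{lemma}\label{move}
Let $V\subseteq\Gamma$ be an abelian subgroup normalized by $Y\in\Gamma$. Suppose $X,Z,C\in V$ satisfy
\[
Y^uXY^{-u}=XZ^{au}C^{bu^2}\qquad(u\in\bbZ)
\]
for integers $a,b$ with $1\le|a|\le2$ and $|b|\le1$. We allow $C=I$. Fix $c\ge1$. Let $S$ be a positive integer, let $N_X,N_Y,N_C,N_Z,N_Z'\ge S^{12}/c$, and suppose $N_Z,N_Z'\le cN_X$. Then $f=X[N_X]\,(Z[N_Z]-Z[N_Z'])\,C[N_C]$ satisfies
\[
\norm{Y[N_Y]f}\lesssim S^{-1/2}\qquad\text{and}\qquad\norm{fY[N_Y]}\lesssim S^{-1/2},
\]
with constants depending only on $c$.
\end{lemma}

\begin{proof}
We may assume $S$ is large. For a character $\chi$ of $V$, put $\chi_u(g)=\chi(Y^ugY^{-u})$, and extend characters linearly. Since $h\mapsto hh^*$ is operator convex,
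\begin{equation}\label{avg}
\norm{Y[N_Y]f}^2\le\Big\|\sum_u\mu_{N_Y}(u)\lambda_Y^uff^*\lambda_Y^{-u}\Big\|
=\sup_\chi\sum_u\mu_{N_Y}(u)|\chi_u(f)|^2.
\end{equation}
The same bound holds for $\norm{fY[N_Y]}^2$ with $Y^{-1}$ in place of $Y$. That only changes the sign of $a$, so it suffices to estimate the right side of~\eqref{avg}.

Write $\chi(X)=e^{2\pi i\xi}$, $\chi(Z)=e^{2\pi i\theta}$ and $\chi(C)=e^{2\pi i\kappa}$ with $\xi,\theta,\kappa\in(-\frac12,\frac12]$. Call $\chi$ \emph{bad} if
\[
|\xi|\le S/N_X,\qquad|\kappa|\le S^{-11},\qquad 1/(SN_X)\le|\theta|\le S^{-11}.
\]
If $\chi$ is not bad, then $|\chi(f)|\lesssim1/S$ by~\eqref{muhat}. In any case $|\chi(f)|\le2$.

We claim that a progression $\{u_0+lS^4:0\le l<S\}$ contains at most two $u$ for which $\chi_u$ is bad. Otherwise, after replacing $\chi$ by one of the $\chi_u$, there are bad characters $\chi,\chi_u,\chi_{u'}$ with $S^4\le u<u'<S^5$ and $u'-u\ge S^4$. Now
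\[
|\xi+au\theta+bu^2\kappa|\le cS^{-11}+2S^{-6}+S^{-1}<\tfrac12 .
\]
Since $\chi_u$ is bad, the left side is therefore at most $S/N_X$. It follows that $|a\theta+bu\kappa|\le2/(S^3N_X)$, and likewise for $u'$. The identity
\[
(u'-u)a\theta=u'(a\theta+bu\kappa)-u(a\theta+bu'\kappa)
\]
gives $|\theta|\le4/(S^2N_X)$. For $S>4$ this contradicts the badness of $\chi$, and the claim follows.

The integers in $[N_Y,3N_Y]$ are covered by $O(N_Y/S)$ such progressions. So the $u$ for which $\chi_u$ is bad have $\mu_{N_Y}$-measure $O(1/S)$, and~\eqref{avg} is $O(1/S)$.
\end{proof}

We next construct the sign functions. Fix the constants
\[
(r_1,\dots,r_m)=\begin{cases}(1,3,1),&m=3,\\(1,5,3,1),&m=4,\end{cases}
\qquad r_{i+m}=r_i,\qquad\rho=r_1+\dots+r_m,\qquad L=3^{24\rho+1}.
\]
Note that $\sum_{i\notin W_j}r_i=\rho$ for every window $W_j$. Let $K=\bbZ/2L\bbZ$ and $J=\{1,2,3,m+1\}$. The following is a standard estimate of Salem--Zygmund type~\cite{SZ}.

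\begin{lemma}\label{flat}
There is a map $\eps=(\eps_j)_{j\in J}\colon\bbZ\to K^J$ such that, for every non-trivial character $\chi$ of $K^J$ and every $N\ge1$,
\[
\sup_\theta\Big|\sum_{t=1}^N\chi(\eps(t))e^{2\pi it\theta}\Big|\lesssim\sqrt{N\log2N}.
\]
\end{lemma}

\begin{proof}
Choose the $\eps(t)$ independently and uniformly. For fixed $\chi$, $\theta$ and $N\ge2$, Hoeffding's inequality shows that the modulus of the sum exceeds $8\sqrt{N\log N}$ with probability at most $4N^{-16}$. Apply this to $\theta\in N^{-2}\bbZ/\bbZ$ and use the Borel--Cantelli lemma. The remaining $\theta$ are covered because the sum has Lipschitz constant at most $2\pi N^2$.
\end{proof}

Fix such an $\eps$. For non-trivial $\chi$, the operator norms on the group $\bbZ$ satisfy
\begin{equation}\label{onevar}
\norm{\chi(\eps)1_{[N,3N]}}\lesssim\sqrt{N\log2N},\qquad
\norm{\chi(\eps)\mu_N}\lesssim\sqrt{(\log2N)/N},
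\end{equation}
the second again by summation by parts.

Let $v$ be a bijection from $K$ onto the set of odd integers in $(-2L,2L)$. For $j\in J$ and $z\in\bbZ^{2m}$, define
\[
\zeta_j(z)=\sum_{i\notin W_j}\eps_j(z_i),\qquad v_j(z)=v(\zeta_j(z)),\qquad s_j(z)=\operatorname{sgn}v_j(z),
\]
and put $\zeta=(\zeta_j)_{j\in J}$. For a character $\chi=(\chi_j)$ of $K^J$ we have
\[
\chi(\zeta(z))=\prod_{i=1}^{2m}\chi^{(i)}(\eps(z_i)),
\]
where the $j$th component of $\chi^{(i)}$ is $\chi_j$ if $i\notin W_j$ and is trivial otherwise. Call $i$ \emph{oscillating} for $\chi$ if $\chi^{(i)}$ is non-trivial, that is, if $i\notin W_j$ for some $j$ with $\chi_j\ne1$.

Both $v$ and $\operatorname{sgn}v$ have mean zero on $K$. Hence each of $v_j$ and $s_j$ is a fixed linear combination of functions $\chi(\zeta)$ whose oscillating indices are exactly those outside $W_j$. We call this its \emph{character expansion}.

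For a vector $N=(N_1,\dots,N_{2m})$ of positive integers and a function $D$ on $\bbR^{2m}$, put
\[
D_N(z)=\frac{D(z_1/N_1,\dots,z_{2m}/N_{2m})}{N_1\cdots N_{2m}}.
\]
The \emph{box} of $N$ is the set of $z\in\bbZ^{2m}$ with $z_i\in[N_i,3N_i]$ for all $i$. The \emph{$j$-tube} of $N$ is the larger set where this is required only for $i\notin W_j^\circ$.

\begin{lemma}\label{smooth}
If $D$ is smooth and supported in $(1,3)^{2m}$, and $\chi$ is a character of $K^J$, then
\[
\norm{\chi(\zeta)D_N}\lesssim\|\widehat D\|_{L^1}\prod_{i\text{ oscillating}}\sqrt{(\log2N_i)/N_i}.
\]
\end{lemma}

\begin{proof}
By Fourier inversion, $\chi(\zeta)D_N$ is the integral against $\widehat D(\theta)\,d\theta$ of the product functions
\[
\prod_{l=1}^{2m}N_l^{-1}\chi^{(l)}(\eps(z_l))\,e^{2\pi i\theta_lz_l/N_l}\,1_{[N_l,3N_l]}(z_l).
\]
Each is a convolution of $2m$ factors. Bound the oscillating factors by~\eqref{onevar} and the others by their $\ell^1$-norms, which are at most $3$.
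\end{proof}

\begin{lemma}\label{tube}
Let $j\in J$, let $\phi$ be $s_j$ or $v_j$, and let $F$ be a finite subset of the $j$-tube of $N$. There is a finitely supported function $y$ which equals $\phi$ on $F$, vanishes off the $j$-tube, and satisfies
\[
\norm y_A\lesssim(\log2N_j)(\log2N_{j+m-1})\prod_{i\notin W_j}\sqrt{N_i\log2N_i}.
\]
\end{lemma}

\begin{proof}
The $W_j$-coordinates of the points of $F$ describe a finite set $F'\subseteq H_j$. Since $H_j$ is amenable, there is a finite non-empty $B\subseteq H_j$ with $|F'B|\le4|B|$. The finitely supported function
\[
h(g)=|B|^{-1}(\lambda_g1_B\mid1_{F'B})
\]
equals $1$ on $F'$ and has $\norm h_A\le2$.

Multiply $h$ by $1_{[N_i,3N_i]}(z_i)$ for the two endpoints $i$ of $W_j$, and call the result $h'$. By (R1), each of these indicators is an integral of characters of $H_j$ against a modulated Dirichlet kernel, whose $L^1$-norm is $O(\log2N_i)$. Thus $\norm{h'}_A\lesssim(\log2N_j)(\log2N_{j+m-1})$. Put
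\[
y(z)=\phi(z)\,h'(z_j,\dots,z_{j+m-1})\prod_{i\notin W_j}1_{[N_i,3N_i]}(z_i).
\]
By the character expansion of $\phi$, this is a fixed linear combination of convolutions of $h'$ with functions $\chi^{(i)}(\eps)1_{[N_i,3N_i]}$, $i\notin W_j$, where every $\chi^{(i)}$ is non-trivial. Now apply~\eqref{holder} and~\eqref{onevar}.
\end{proof}

\section{Constructing a singular pair}\label{S:pair}

In this section we build a singular pair for $\Gamma$. The construction has stages indexed by $n\ge2$, each consisting of four steps. Implied constants are independent of $n$.

Put $T_n=3^{48n}$, so that
\begin{equation}\label{Ln}
L^n=3^nT_n^{\rho/2}.
\end{equation}
For $0\le k\le4$, define a vector $N^{n,k}$ by setting $N^{n,k}_i=T_n^{r_i}$ for $i\notin\{3,\dots,m+2\}$ and taking the other entries from the table below. The last column assigns a window $W_{j(k)}$ to the step from row $k-1$ to row $k$. These two rows agree outside $W_{j(k)}^\circ$.
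\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|ccc|c}
k&3\le i\le m&i=m+1&i=m+2&j(k)\\\hline
0&T_{n-1}^{r_i}&T_{n-1}&T_{n-1}^{r_2}&\\
1&T_{n+1}^{r_i}&T_{n-1}&T_{n-1}^{r_2}&2\\
2&T_{n+1}^{r_i}&T_n^{r_2}&T_{n-1}^{r_2}&3\\
3&T_{n+1}^{r_i}&T_n^{r_2}&T_{n+1}^{r_2}&m+1\\
4&T_{n+1}^{r_i}&T_{n+1}&T_{n+1}^{r_2}&3
\end{array}
\]
Each $N^{n,k}_i$ is within a constant factor of $T_n^{r_i}$, except when $i=m+1$ and $k\in\{2,3\}$. Since $m+1$ belongs to every $W_{j(k)}$,
\begin{equation}\label{spect}
T_n^\rho\lesssim\prod_{i\notin W_j}N_i^{n,k}\lesssim T_n^\rho\qquad\text{if $j=j(k)$, or if $k=1$ and $j\in J$.}
\end{equation}

At stage $n$ we identify $\bbZ^{2m}$ with a subset of $\Gamma$ by $z\mapsto\Phi(z)$ if $n$ is even, and by $z\mapsto\Phi(z)^\tr$ if $n$ is odd. Transposition is an anti-automorphism, so the estimates of Section~\ref{S:est} apply at every stage. By (R3), the point with coordinates $z$ at stage $n$ has coordinates $\tau z$ at stage $n+1$.

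Let $\Psi(t)=\prod_{i=1}^{2m}\psi(t_i)$. In the coordinates of stage $n$, let $F_{n,k}\subseteq\Gamma$ be the box of $N^{n,k}$, and define probability measures on $\Gamma$ by
\[
w_{n,k}=\Psi_{N^{n,k}}\qquad(0\le k\le3).
\]
Finally, put $w_{n,4}=w_{n+1,0}$, and let $\Omega_{n,k}$ be the support of $w_{n,k}$. Clearly $\Omega_{n,k}\subseteq F_{n,k}$ for $k\le3$. The next lemma deals with the change of coordinates between stages.

\begin{lemma}\label{switch}
There is $n_0\geq 2$ such that, for $n\ge n_0$ and in the coordinates of stage $n$,
\[
w_{n,4}=\Psi_{N^{n,4}}+D_{N^{n,4}},
\]
where $D$ depends on $n$, is smooth and supported in $(1,3)^{2m}$, and satisfies $\|\widehat D\|_{L^1}\lesssim1/T_n$. In particular, $\Omega_{n,4}\subseteq F_{n,4}$.
\end{lemma}

\begin{proof}
Write $N=N^{n,4}$ and read indices modulo $2m$. The table shows that $N^{n+1,0}_{i+m}=N_i$. Hence $w_{n,4}=(\Psi\circ Q)_N$, where $Q$ is the polynomial map given by
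\[
Q(t)_i=(\tau z)_{i+m}/N_i,\qquad z=(N_1t_1,\dots,N_{2m}t_{2m}).
\]
Give the variable $z_l$ the weight $r_l$. By (R3), every monomial of $(\tau z)_{i+m}-z_i$ has weight at most $r_i-1$. As $\tau$ is an involution, both $Q-\mathrm{id}$ and $Q^{-1}-\mathrm{id}$ have degree at most three and coefficients $O(1/T_n)$. So for large $n$, the function $D=\Psi\circ Q-\Psi$ is supported in $(1,3)^{2m}$, and its derivatives of order at most $2m+2$ are $O(1/T_n)$. This gives the bound on $\widehat D$.
\end{proof}

From now on $n\ge n_0$. We call the sets $\Omega_{n,k}$ with $0\le k\le3$ the \emph{cells}. Note that $\Omega_{n,4}$ is the cell $\Omega_{n+1,0}$. Tubes of $N^{n,k}$ are taken in the coordinates of stage $n$.

\begin{lemma}\label{cells}
The cells are pairwise disjoint. For $1\le k\le4$, the $j(k)$-tube of $N^{n,k}$ contains $\Omega_{n,k-1}$ and $\Omega_{n,k}$ and meets no other cell. The $1$-tube and the $(m+1)$-tube of $N^{n,1}$ contain $\Omega_{n,1}$ and meet no other cell.
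\end{lemma}

\begin{proof}
All entries of our vectors are powers of $3^{48}$, so the intervals $[N,3N]$ for different entries $N$ are disjoint. Also, $T_{n-1}$, $T_{n+1}$ and $T_n^{r_2}$ are distinct. In particular, $F_{n,0},\dots,F_{n,4}$ are pairwise disjoint.

The indices $1$ and $2m$ lie in no $W_j^\circ$. Therefore every box and tube of stage $n$ lies in the set $\Sigma_n$ of points whose stage $n$ coordinates satisfy $z_1,z_{2m}\in[T_n,3T_n]$. Suppose $\Sigma_n$ meets a cell $\Omega_{n',k'}$, where $k'\le3$. If $n'-n$ is even, the first coordinate shows that $n'=n$. If $n'-n$ is odd, then since $(\tau z)_{m+1}=z_1$ and $(\tau z)_m=z_{2m}$, we get
\[
N^{n',k'}_m=N^{n',k'}_{m+1}=T_n.
\]
By the table, this forces $(n',k')=(n+1,0)$. So $\Sigma_n$ meets only the cells $\Omega_{n,l}\subseteq F_{n,l}$, $0\le l\le4$. This proves the first assertion.

The $j$-tube of $N^{n,k}$ contains $F_{n,l}$ if rows $k$ and $l$ agree outside $W_j^\circ$, and misses $F_{n,l}$ otherwise. For $j=2$, the entry $m+1$ separates rows $0,1$ from the others. For $j=3$, the entries $3$ and $m+2$ divide the rows into the classes $\{0\}$, $\{1,2\}$ and $\{3,4\}$. For $j=1$ and $j=m+1$, the entries $m$ and $m+1$ divide them into $\{0\}$, $\{1\}$, $\{2,3\}$ and $\{4\}$. The remaining assertions follow.
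\end{proof}

We now define the contribution of each step. Put $\beta_{n,1}=L^{1-n}$, and $\beta_{n,k}=L^{-n}$ for $k=2,3,4$. Let $\sigma_{n,k}$ be the function $s_{j(k)}$ in the coordinates of stage $n$, and set
\[
x_{n,k}=\beta_{n,k}^{-1}\,\sigma_{n,k}\,(w_{n,k}-w_{n,k-1}),\qquad1\le k\le4.
\]

\begin{lemma}\label{steps}
We have $\norm{x_{n,k}}\lesssim n^43^{-n}$. There is a finitely supported function $y_{n,k}$ with $\norm{y_{n,k}}_A\lesssim n^43^{-n}$ which equals $\beta_{n,k}\sigma_{n,k}$ on $\Omega_{n,k-1}\cup\Omega_{n,k}$ and vanishes on all other cells.
\end{lemma}

\begin{proof}
Lemmas~\ref{tube} and~\ref{cells} provide $y_{n,k}$. By~\eqref{spect} and~\eqref{Ln},
\[
\norm{y_{n,k}}_A\lesssim L^{-n}n^{2+m/2}T_n^{\rho/2}\le n^43^{-n}.
\]

For $x_{n,k}$, let $j=j(k)$, and consider first $s_j\cdot(\Psi_{N^{n,k}}-\Psi_{N^{n,k-1}})$. By the character expansion, it is a fixed linear combination of convolution products. Each has $m$ oscillating factors $\chi^{(i)}(\eps)\mu_{N_i^{n,k}}$, $i\notin W_j$, and the factor
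\[
\Delta=\prod_{i\in W_j}e_i(1)[N^{n,k}_i]-\prod_{i\in W_j}e_i(1)[N^{n,k-1}_i],
\]
where the products are in increasing order. By~\eqref{onevar} and~\eqref{spect}, the product of the norms of the oscillating factors is $O(n^2T_n^{-\rho/2})$.

We claim that $\norm\Delta\lesssim9^{-n}$. Only one entry changes in the step, except when $m=4$ and $k=1$. In that case we change entry $3$ and then entry $4$. To each change we apply Lemma~\ref{move} with $S=81^n$, so that $S^{12}=T_n$. We take $X,Z,C,Y$ to be the elements $e_i(1)$ with the following indices, where a dash means $C=I$.
\[
\begin{array}{c|c|c}
&m=3&m=4\\\hline
k=1&(2,3,-,4)&(2,3,4,5),\text{ then }(3,4,-,5)\\
k=2,4&(5,4,-,3)&(6,5,4,3)\\
k=3&(4,5,-,6)&(5,6,-,7)
\end{array}
\]
In each case the indices form an interval in $W_j$ with $Y$ at one end, and any remaining factor is a contraction. The required relations are those of (R2). All entries are at least $T_{n-1}$, and both values of the entry for $Z$ are at most a constant times the entry for $X$. So the lemma applies with $c$ independent of $n$, which proves the claim.

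When $k=4$, Lemma~\ref{switch} gives the additional term $s_3D_{N^{n,4}}$. By Lemma~\ref{smooth}, its norm is $O(n^2T_n^{-\rho/2-1})$. In all cases, then, $\norm{x_{n,k}}\lesssim L^nn^2T_n^{-\rho/2}9^{-n}=n^23^{-n}$.
\end{proof}

Consecutive steps have equal amplitudes, except at the cell $\Omega_{n,1}$, where the amplitude is divided by $L$. The next lemma supplies the correction needed there.

\begin{lemma}\label{gadget}
There is a real function $R$ on $\Xi=\{\pm1\}^2\times v(K)^2$ such that
\begin{enumerate}
\item $\big(a/L-b+R(a,b,c,d)\big)\,(La+b+c+d)=0$ for all $(a,b,c,d)\in\Xi$; and
\item the average of $R$ is zero when any one of the four variables is held fixed.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the signed measure
\[
\nu=\delta_{(1,1,-L,-1)}-\delta_{(-1,1,L,-1)}
+\sum_{l=0}^{L-1}\big(\delta_{(1,-1,2l+2-L,-2l-1)}-\delta_{(1,1,2l-L,-2l-1)}\big).
\]
As $L$ is odd, all these points lie in $\Xi$. They all satisfy $La+b+c+d=0$. The four marginals of $\nu$ are
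\[
\delta_1-\delta_{-1},\qquad L(\delta_{-1}-\delta_1),\qquad0,\qquad0,
\]
the third by telescoping. Let $P=|\Xi|\,\nu/(2L)$, viewed as a function on $\Xi$. Its averages with $a$, $b$, $c$ or $d$ held fixed are $a/L$, $-b$, $0$ and $0$ respectively. Take $R=P-a/L+b$.
\end{proof}

In the coordinates of stage $n$, put
\[
x_n'=L^nR(s_2,s_3,v_1,v_{m+1})\,w_{n,1}.
\]

\begin{lemma}\label{corr}
We have $\norm{x_n'}\lesssim n^43^{-n}$. There is a finitely supported function $y_n'$ with $\norm{y_n'}_A\lesssim n^43^{-n}$ which equals $L^{-n}(v_1+v_{m+1})$ on $\Omega_{n,1}$ and vanishes on all other cells.
\end{lemma}

\begin{proof}
For $y_n'$, apply Lemma~\ref{tube} to $v_1$ and to $v_{m+1}$, and use Lemma~\ref{cells} and~\eqref{spect} as before.

The function $R(s_2,s_3,v_1,v_{m+1})$ is a fixed function of $\zeta\in K^J$. By Lemma~\ref{gadget}(b), its Fourier expansion involves only characters with at least two non-trivial components. The oscillating indices of such a character include the complements of two different windows. Hence the corresponding $r_i$ add up to at least $\rho+1$. Lemma~\ref{smooth} gives
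\[
\norm{x_n'}\lesssim L^nn^mT_n^{-(\rho+1)/2}=n^m3^{-23n}.\qedhere
\]
\end{proof}

It remains to add up the pieces.

\begin{theorem}\label{exists}
The groups $\SL_3(\bbZ)$ and $\SP_4(\bbZ)$ have singular pairs.
\end{theorem}

\begin{proof}
For $M\ge n_0$, put
\begin{align*}
x^{(M)}&=L^{n_0-1}w_{n_0,0}+\sum_{n=n_0}^M\Big(x_n'+\sum_{k=1}^4x_{n,k}\Big),\\
y^{(M)}&=L^{1-n_0}1_{\Omega_{n_0,0}}+\sum_{n=n_0}^M\Big(y_n'+\sum_{k=1}^4y_{n,k}\Big).
\end{align*}
By Lemmas~\ref{steps} and~\ref{corr}, $x^{(M)}$ converges in $C_r^*(\Gamma)$ to some $x$, and $y^{(M)}$ converges in $A(\Gamma)$ to some $y$.

The function $x^{(M)}$ is supported on the cells $\Omega_{n,k}$ with $n\le M$ and $0\le k\le4$. We compute the pointwise product $x^{(M)}y^{(M)}$ on each of them. Let $n\le M$ and $k\in\{0,2,3\}$. On $\Omega_{n,k}$,
\[
x^{(M)}=\beta^{-1}(\sigma-\sigma')w_{n,k}\qquad\text{and}\qquad y^{(M)}=\beta(\sigma+\sigma').
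\]
Here $\beta=\beta_{n,k+1}$, $\sigma'=\sigma_{n,k+1}$, and $\sigma$ is the sign function of the preceding step (with $\sigma=1$ on $\Omega_{n_0,0}$). Since $\sigma^2=\sigma'^2=1$, the product is zero. On $\Omega_{n,1}$,
\begin{align*}
x^{(M)}&=L^n\big(s_2/L-s_3+R(s_2,s_3,v_1,v_{m+1})\big)w_{n,1},\\
y^{(M)}&=L^{-n}(Ls_2+s_3+v_1+v_{m+1}),
\end{align*}
and the product is zero by Lemma~\ref{gadget}(a). On the last cell $\Omega_{M,4}$ only one step contributes, and the product is $w_{M,4}$. Thus
\[
x^{(M)}(g)\,y^{(M)}(g)=w_{M,4}(g)\qquad(g\in\Gamma).
\]
Summing over $g$ gives $\pair{x^{(M)},y^{(M)}}=1$, so $\pair{x,y}=1$. On the other hand, a given $g$ lies in at most one cell. Letting $M\to\infty$ gives $x(g)y(g)=0$.
\end{proof}

\section{The spectral theorem for weak-$*$ closed bimodules}\label{S:bim}

We now return to Cartan triples. We first show that a singular pair prevents spectral synthesis, and then determine the lattices for which this can happen.

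\subsection{Bimodules with the same spectral set}
By Theorem~\ref{exists} and Lemma~\ref{perm}, the following theorem applies to every countable group containing a finite index subgroup of $\SL_3(\bbZ)$ or $\SP_4(\bbZ)$. Its other hypotheses hold for the Cartan pair of any free probability measure preserving action of such a group.

\begin{theorem}\label{main}
Let $(\M,\N,\D)$ be a full Cartan triple, and let $\Gamma$ be a countable group with a singular pair. Suppose $g\mapsto u_g$ is a representation of $\Gamma$ by unitaries in $\M$ which normalize $\D$, with $E(u_g)=0$ for $g\ne1$. Suppose also that $\N$ has a faithful normal state $\varphi$ invariant under conjugation by the $u_g$. Then spectral synthesis fails. More precisely:
\begin{enumerate}
\item There are weak-$*$ closed $\N$-bimodules $\B_p$, indexed by the projections $p\in\D$, which have the same Bures closure and the same spectral set, and satisfy $\B_p\subseteq\B_{p'}$ if and only if $p\le p'$.
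\item There is a weak-$*$ closed algebra $\T\subseteq\M$ with $\T\cap\T^*=\N$ which is not Bures closed.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $(x,y)$ be a singular pair. The faithful state $\varphi\circ E$ restricts to the canonical trace on the span of the $u_g$. So $\lambda_g\mapsto u_g$ extends to an embedding of $C_r^*(\Gamma)$ in $\M$, and we regard $x$ as an element of $\M$. The $u_g$ normalize $\N$, so
\[
\B_0=\overline{\operatorname{span}}^{\,w*}\{bu_g: b\in\N,\ x(g)\ne0\}
\]
is an $\N$-bimodule. Its Bures closure $\B_1$ is a weak-$*$ closed $\N$-bimodule. For finite $F\subseteq\Gamma$, the sum $x_F=\sum_{g\in F}x(g)u_g$ lies in $\B_0$, and
\[
E\big((x-x_F)^*(x-x_F)\big)=\sum_{g\notin F}|x(g)|^2\,I.
\]
Hence $x\in\B_1$.

Write $y(g)=(\lambda_g\xi\mid\eta)$ with $\xi,\eta\in\ell^2(\Gamma)$. Represent $\M$ on the GNS space of $\varphi\circ E$, with cyclic vector $\xi_0$. For $b\in\N$, the invariance of $\varphi$ gives
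\[
(bu_h\xi_0\mid u_k\xi_0)=\varphi\big(u_k^*bu_k\,E(u_{k^{-1}h})\big)=\delta_{h,k}\,\varphi(b).
\]
So we may form $\tilde\xi=\sum_h\xi(h)u_h\xi_0$ and $\tilde\eta=\sum_h\eta(h)u_h\xi_0$, and the normal functional $\omega=(\,\cdot\,\tilde\xi\mid\tilde\eta)$ satisfies $\omega(bu_g)=\varphi(b)y(g)$. Thus $\omega$ vanishes on $\B_0$. By norm continuity, $\omega(bx)=\varphi(b)\pair{x,y}=\varphi(b)$. Consequently,
\begin{equation}\label{notin}
px\notin\B_0\quad\text{for every non-zero projection }p\in\D.
\end{equation}

(a) Put $\B_p=\{b\in\B_1:p^\perp b\in\B_0\}$. As $p$ is central in $\N$, this is a weak-$*$ closed $\N$-bimodule between $\B_0$ and $\B_1$. Its Bures closure is $\B_1$, so its spectral set does not depend on $p$, by Theorem~\ref{dfp}. Clearly $p\le p'$ implies $\B_p\subseteq\B_{p'}$. Conversely, if $\B_p\subseteq\B_{p'}$, then $px\in\B_{p'}$, and~\eqref{notin} gives $(p')^\perp p=0$.

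(b) We claim that $pxp^\perp\notin\B_0$ for some projection $p\in\D$. If not, then $px-xp=pxp^\perp-p^\perp xp\in\B_0$ for every $p$, and so $dx-xd\in\B_0$ for every $d\in\D$. The weak-$*$ closed convex hull of $\{wxw^*:w\in\D\text{ unitary}\}$ therefore lies in $x+\B_0$. By the Markov--Kakutani theorem, this hull meets $\D'\cap\M=\N$. Since $E$ is constant on the hull, it contains $E(x)=x(1)I$. But $x(1)I\in\B_0$, so $x\in\B_0$, contradicting~\eqref{notin}.

For such a $p$, let $\T=\N+p\B_0p^\perp$. It is a weak-$*$ closed algebra with $\T\cap\T^*=\N$. The operator $pxp^\perp$ is not in $\T$, but it is the Bures limit of the elements $px_Fp^\perp\in\T$.
\end{proof}

\subsection{Lattices in semisimple Lie groups}
Throughout this subsection, $G$ is a connected semisimple Lie group with finite center. A lattice in $G$ need not contain any of the groups considered so far. We get around this by coupling it with another discrete subgroup, as in the theory of measure equivalence~\cite{Fur}.

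\begin{lemma}\label{discrete}
If a simple factor of $G$ has real rank at least two, then $G$ has a discrete subgroup with a singular pair.
\end{lemma}

\begin{proof}
The Lie algebra of $G$ contains that of $G_0$, where $G_0$ is $\SL_3(\bbR)$ or $\SP_4(\bbR)$; see~\cite[I.1.6.2]{Ma}. The complexification of $G_0$ is simply connected, so the inclusion integrates to an algebraic homomorphism $G_0\to\operatorname{Ad}(G)$ with finite kernel and closed image. It maps a torsion-free finite index subgroup of $\SL_3(\bbZ)$ or $\SP_4(\bbZ)$ isomorphically onto a discrete subgroup of $\operatorname{Ad}(G)$. Take the preimage of this subgroup in $G$, and apply Theorem~\ref{exists} and Lemma~\ref{perm}.
\end{proof}

\begin{lemma}\label{amp}
If a Cartan pair $(\M,\D)$ satisfies spectral synthesis, then so does its amplification $(\M\overline\otimes B(\ell^2),\D\overline\otimes\ell^\infty)$.
\end{lemma}

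\begin{proof}
Let $\B$ be a weak-$*$ closed $\D\overline\otimes\ell^\infty$-bimodule. Each $\B_{ij}=\{b\in\M:b\otimes E_{ij}\in\B\}$ is a weak-$*$ closed $\D$-bimodule, hence is Bures closed. A matrix $b$ belongs to $\B$ exactly when $b_{ij}\in\B_{ij}$ for all $i,j$. The maps $b\mapsto b_{ij}$ are Bures continuous because $b_{ij}^*b_{ij}\le(b^*b)_{jj}$. So $\B$ is Bures closed.
\end{proof}

\begin{theorem}\label{lattices}
For a lattice $\Lambda$ in $G$, the following are equivalent.
\begin{enumerate}
\item Every simple factor of $G$ has real rank at most one.
\item $\Lambda$ has the AP.
\item Whenever $\Lambda$ acts on a von Neumann algebra $\N$ and the action on its center $\D$ is properly outer, the full Cartan triple $(\N\rtimes\Lambda,\N,\D)$ satisfies spectral synthesis.
\item For every free probability measure preserving action of $\Lambda$ on a standard space $X$, the Cartan pair $(L^\infty(X)\rtimes\Lambda,L^\infty(X))$ satisfies spectral synthesis.
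\end{enumerate}
\end{theorem}

\begin{proof}
If (a) holds, then $G$ and $\Lambda$ are weakly amenable~\cite{CH}, so they have the AP~\cite{HK}. The implication (b)$\Rightarrow$(c) is the theorem of Cameron and Smith~\cite{CS2}: for a properly outer action on $\N$ of a discrete group with the AP, the weak-$*$ closed $\N$-bimodules in the crossed product are Bures closed. Clearly (c) implies (d).

Suppose (a) fails, and let $\Gamma\subseteq G$ be given by Lemma~\ref{discrete}. Since $G$ is unimodular, $\Lambda$ acts by right translation on $Y=(\Gamma\backslash G)\times\bbN$ preserving an infinite, $\sigma$-finite, non-atomic measure. Let $X_0$ be the probability space of the Poisson point process on $Y$ with this intensity. Its points are countably infinite sets $\pi\subseteq Y$, and $\Lambda$ preserves its measure. Let $X_1$ be any free probability measure preserving $\Lambda$-space. The diagonal action on $X=X_0\times X_1$ is free, and we show that it violates (d).

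The group $\Gamma\times\Lambda$ acts freely on $\tilde X=X\times G\times\bbN$ by
\[
(\gamma,\ell)(t,g,k)=(\ell t,\gamma g\ell^{-1},k),
\]
preserving the product measure. Define $\alpha\colon\tilde X\to X$ by
\[
\alpha\big((\pi,t_1),g,k\big)=\big(\pi\cup\{(\Gamma g,k)\},\,t_1\big).
\]
This map is $\Gamma$-invariant and $\Lambda$-equivariant. The Mecke formula~\cite[Theorem~4.1]{LP} states that, for measurable $f\ge0$,
\[
\int_{X_0}\int_Yf(\pi\cup\{s\},s)\,ds\,d\pi=\int_{X_0}\sum_{s\in\pi}f(\pi,s)\,d\pi.
\]
So, modulo null sets, the fibers of $\alpha$ are countably infinite, and the measure on $\tilde X$ is the integral over $X$ of the counting measures on the fibers. Enumerating the fibers measurably identifies $\tilde X$ with $X\times\bbN$. Each $(\Gamma\times\Lambda)$-orbit then lies in a single class of the equivalence relation
\[
\mathcal R=\{((t,i),(t',i')):t'\in\Lambda t\}.
\]
The Cartan pair of $\mathcal R$ is the amplification of $(L^\infty(X)\rtimes\Lambda,L^\infty(X))$.

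A fundamental domain for $\Lambda$ in $G$ gives a second identification,
\[
\tilde X\cong\big((X\times G)/\Lambda\big)\times\Lambda\times\bbN.
\]
The first factor has finite measure, and $\Gamma$ acts on it freely, preserving the measure. Let $\Gamma$ act on the product through this factor alone. The new action is free, preserves a probability measure equivalent to the given measure, and has its orbits inside $(\Gamma\times\Lambda)$-orbits. It therefore gives a representation $g\mapsto u_g$ in the von Neumann algebra of $\mathcal R$ satisfying the hypotheses of Theorem~\ref{main}. So the amplification fails spectral synthesis, and (d) fails by Lemma~\ref{amp}.
\end{proof}

\section{Examples}\label{S:ex}

We close with some concrete triples and with the consequences of Theorem~\ref{exists} for Fourier algebras.

\subsection{Automorphisms of tori}
For $n\ge2$, the action of $\SL_n(\bbZ)$ on $\mathbb T^n$ is essentially free and ergodic. So $\VN(\bbZ^n)$ is a Cartan MASA in the II$_1$ factor $\VN(\bbZ^n\rtimes\SL_n(\bbZ))$. By Theorems~\ref{main} and~\ref{lattices}, this pair satisfies spectral synthesis if and only if $n=2$.

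\subsection{Tensor products}
Let $(\M,\D)$ be the preceding pair with $n=3$, and let $\mathcal Q$ be a factor with separable predual. Then $(\M\overline\otimes\mathcal Q,\D\overline\otimes\mathcal Q,\D\otimes I)$ is a full Cartan triple~\cite[Section~6.2]{DFP}, and Theorem~\ref{main} applies to the unitaries $u_g\otimes I$. If $\mathcal Q$ has a Cartan MASA $\mathcal A$, the theorem also applies to $(\M\overline\otimes\mathcal Q,\D\overline\otimes\mathcal A)$. Thus synthesis fails for Cartan MASAs in some factors of type II$_\infty$ and of type III as well.

\subsection{Fourier algebras}

\begin{corollary}
A group with a singular pair fails Ditkin's condition at infinity. A connected semisimple Lie group with finite center satisfies this condition if and only if all its simple factors have real rank at most one.
\end{corollary}

\begin{proof}
If $(x,y)$ is a singular pair for $\Gamma$, then $\pair{x,hy}=0$ for all finitely supported $h$, and hence for all $h\in A(\Gamma)$. So $y\notin\overline{yA(\Gamma)}$. If $\Gamma$ is a discrete subgroup of $G$, restriction maps $A(G)$ contractively onto $A(\Gamma)$~\cite{He}, so $G$ also fails the condition. By Lemma~\ref{discrete}, this applies when a simple factor has real rank at least two. Otherwise $G$ is weakly amenable and $A(G)$ has an approximate identity~\cite{CH}.
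\end{proof}

A subset $\Sigma$ of a discrete group $\Gamma$ is a \emph{set of synthesis} if every element of $\VN(\Gamma)$ supported in $\Sigma$ lies in the weak-$*$ closed span of $\{\lambda_g:g\in\Sigma\}$. If $(x,y)$ is a singular pair, then $y$ shows that the support of $x$ is not such a set. In particular, no sequence of partial sums of the Fourier series of $x$ converges to $x$, in contrast with the theorem of Mei and Vargas-Loaiza~\cite{MV} for hyperbolic groups. The skipped blocking argument of Banach space theory~\cite{BR} now answers the union problem for the Fourier algebras of these groups. It has no bearing on the classical abelian case.

\begin{corollary}
A group with a singular pair contains two disjoint sets of synthesis whose union is not a set of synthesis.
\end{corollary}

\begin{proof}
The finitely supported functions are dense in $A(\Gamma)$. By compactness, we can therefore choose finite sets $\emptyset=F_0\subseteq F_1\subseteq\cdots$ exhausting $\Gamma$ with the following property: for each $f$ supported in $F_k$, there is $h$ supported in $F_{k+1}$ with $\norm h_A\le1$ and $\norm f\le2|\pair{f,h}|$.

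If $b\in\VN(\Gamma)$ vanishes on $F_{k+1}\setminus F_k$, it follows that its restriction $b_k$ to $F_k$ satisfies $\norm{b_k}\le2\norm b$. If this happens for infinitely many $k$, the corresponding $b_k$ converge weak-$*$ to $b$. So any set which misses infinitely many of the sets $F_{k+1}\setminus F_k$ is a set of synthesis. Now split the support of $x$ into two parts, according to the parity of the $k$ for which $g\in F_{k+1}\setminus F_k$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AEK} M. Anoussis, G. K. Eleftherakis and A. Katavolos, \emph{Synthetic properties of locally compact groups: preservation and transference}, arXiv:2111.12005.

\bibitem{BR} J. Bourgain and H. P. Rosenthal, \emph{Geometrical implications of certain finite dimensional decompositions}, Bull. Soc. Math. Belg. S\'er. B \textbf{32} (1980), 57--82.

\bibitem{CPZ} J. Cameron, D. R. Pitts and V. Zarikian, \emph{Bimodules over Cartan MASAs in von Neumann algebras, norming algebras, and Mercer's theorem}, New York J. Math. \textbf{19} (2013), 455--486.

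\bibitem{CS1} J. Cameron and R. R. Smith, \emph{Bimodules in crossed products of von Neumann algebras}, Adv. Math. \textbf{274} (2015), 539--561.

\bibitem{CS2} J. Cameron and R. R. Smith, \emph{Intermediate subalgebras and bimodules for crossed products of general von Neumann algebras}, arXiv:1606.02327.

\bibitem{CH} M. Cowling and U. Haagerup, \emph{Completely bounded multipliers of the Fourier algebra of a simple Lie group of real rank one}, Invent. Math. \textbf{96} (1989), 507--549.

\bibitem{CN} J. Crann and M. Neufang, \emph{A non-commutative Fej\'er theorem for crossed products, the approximation property, and applications}, arXiv:1901.08700.

\bibitem{Da} A. M. Davie, \emph{The approximation problem for Banach spaces}, Bull. London Math. Soc. \textbf{5} (1973), 261--266.

\bibitem{DFP} A. P. Donsig, A. H. Fuller and D. R. Pitts, \emph{Cartan triples}, arXiv:1810.05267.

\bibitem{En} P. Enflo, \emph{A counterexample to the approximation problem in Banach spaces}, Acta Math. \textbf{130} (1973), 309--317.

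\bibitem{Ey} P. Eymard, \emph{L'alg\`ebre de Fourier d'un groupe localement compact}, Bull. Soc. Math. France \textbf{92} (1964), 181--236.

\bibitem{FM} J. Feldman and C. C. Moore, \emph{Ergodic equivalence relations, cohomology, and von Neumann algebras. II}, Trans. Amer. Math. Soc. \textbf{234} (1977), 325--359.

\bibitem{Ful} I. Fulman, \emph{Crossed products of von Neumann algebras by equivalence relations and their subalgebras}, Mem. Amer. Math. Soc. \textbf{126} (1997), no.~602.

\bibitem{Fur} A. Furman, \emph{Orbit equivalence rigidity}, Ann. of Math. (2) \textbf{150} (1999), 1083--1108.

\bibitem{HK} U. Haagerup and J. Kraus, \emph{Approximation properties for group $C^*$-algebras and group von Neumann algebras}, Trans. Amer. Math. Soc. \textbf{344} (1994), 667--699.

\bibitem{HL} U. Haagerup and T. de Laat, \emph{Simple Lie groups without the approximation property}, Duke Math. J. \textbf{162} (2013), 925--964.

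\bibitem{He} C. Herz, \emph{Harmonic synthesis for subgroups}, Ann. Inst. Fourier \textbf{23} (1973), 91--123.

\bibitem{KL} E. Kaniuth and A. T.-M. Lau, \emph{Fourier and Fourier--Stieltjes algebras on locally compact groups}, Math. Surveys Monogr. 231, Amer. Math. Soc., 2018.

\bibitem{LS} T. de Laat and M. de la Salle, \emph{Actions of higher rank groups on uniformly convex Banach spaces}, arXiv:2303.01405.

\bibitem{LaS} V. Lafforgue and M. de la Salle, \emph{Noncommutative $L^p$-spaces without the completely bounded approximation property}, Duke Math. J. \textbf{160} (2011), 71--116.

\bibitem{LP} G. Last and M. Penrose, \emph{Lectures on the Poisson process}, Cambridge Univ. Press, 2018.

\bibitem{Ma} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem{MV} T. Mei and S. Vargas-Loaiza, \emph{Fourier rearrangements on discrete groups: $L^p$ and operator-norm subsequence convergence}, arXiv:2609.15823.

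\bibitem{MSS} P. S. Muhly, K.-S. Saito and B. Solel, \emph{Coordinates for triangular operator algebras}, Ann. of Math. (2) \textbf{127} (1988), 245--278.

\bibitem{Op} I. Oppenheim, \emph{Banach property (T) for $\SL_n(\bbZ)$ and its applications}, arXiv:2207.04407.

\bibitem{SZ} R. Salem and A. Zygmund, \emph{Some properties of trigonometric series whose terms have random signs}, Acta Math. \textbf{91} (1954), 245--301.

\bibitem{St} R. Steinberg, \emph{Lectures on Chevalley groups}, Yale University, 1968.

\bibitem{BAP} \emph{The reduced group $C^*$-algebra of $\SL_3(\bbZ)$ does not have the approximation property}, preprint, 2026, arXiv:2612.26699.

\end{thebibliography}

\end{document}
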